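\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Proof}{\par\noindent{\em Proof. }}
\newcommand{\eop}{\nopagebreak\hspace*{\fill}$\Box$\smallskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\hd}{\mathcal H^{d-1}}
\newcommand{\Skew}{\R^{d\times d}_{\rm skew}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\begin{center}
{\Large\bf Piecewise Korn and rigidity inequalities in any dimension with sharp growth of the constant}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
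\end{center}

\bigskip

\begin{abstract}
We show that a body with an arbitrary crack $J$ of finite area, in any dimension, can be cut along additional surfaces of area at most $\theta\hd(J)$ into pieces on which Korn's inequality and the geometric rigidity estimate hold with a uniform constant. The partition depends only on the geometry, and the inequalities hold in $L^p$ for all $1<p<\infty$, without loss of integrability and without an exceptional set. The best constant grows like $\exp(\log^2(1/\theta))$ as $\theta\to0$, up to a factor in the exponent. In particular, it is not polynomial in $1/\theta$. The Korn inequality for functions with small jump sets follows by keeping only the largest piece.
\end{abstract}

\tableofcontents

\section{Introduction}

In the variational theory of brittle fracture \cite{FM}, the energy of a linearly elastic body $\Omega\subset\R^d$ controls the strain $e(u)=\frac12(\nabla u+\nabla u^T)$ in $L^p$ and the area of the jump set $J_u$ of the displacement $u$. The associated function space is $GSBD^p(\Omega)$, see \cite{DM}. For Sobolev functions, Korn's inequality bounds the distance of $\nabla u$ from a constant skew symmetric matrix by $\Vert e(u)\Vert_{L^p}$. This fails in the presence of cracks, since parts of the body that are detached, or nearly so, can rotate at little or no elastic cost.

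One remedy is to discard such parts. Friedrich \cite{F1} proved that for $u\in SBD^2(\Omega)$ and $d=2$ there is a set $F$ of perimeter at most $C\mathcal H^1(J_u)$ outside of which $\nabla u$ is controlled in $L^p$ for $p<2$. Conti, Focardi and Iurlano \cite{CFI} reached the critical exponent in the plane, and Cagnetti, Chambolle and Scardia \cite{CCS} did so in all dimensions and for all $p>1$. See also \cite{CCF} for estimates on $u$ alone and \cite{Ha} for thin domains. These results give information only if the jump set is small, because otherwise $F=\Omega$ is allowed.

For general cracks one needs a \emph{piecewise} inequality, with a different rigid motion on each set of a partition. To our knowledge, such estimates for the gradient have so far been restricted to the plane and have involved a loss of integrability. In \cite{F2}, $\nabla u$ is controlled in $L^p$, $p<2$, by $\Vert e(u)\Vert_{L^2}$, on a partition of length at most $c(\mathcal H^1(J_u)+\mathcal H^1(\partial\Omega))$. The critical exponent and higher dimensions are left open there. Friedrich and Solombrino \cite{FSo} made the length of the added boundary arbitrarily small, again for $d=2$, with $\nabla u$ controlled in $L^1$. In nonlinear elasticity, the counterpart of Korn's inequality is the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}. For cracked bodies there is the qualitative theorem of Chambolle, Giacomini and Ponsiglione \cite{CGP}, a planar estimate for a modification of the deformation \cite{FSc}, and an estimate for voids with a curvature penalization \cite{FKZ}.

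Our main result removes these restrictions. The notation is recalled in Section \ref{sec:pre}.

\begin{theorem}\label{th:main}
Let $d\ge2$ and let $\Omega\subset\R^d$ be open, bounded and connected with Lipschitz boundary. Let $J\subset\Omega$ be a countably $\hd$-rectifiable Borel set with $\hd(J)<\infty$, and let $\theta\in(0,1]$. Then there is a Caccioppoli partition $(P_j)_j$ of $\Omega$ with
\begin{equation}\label{eq:cut}
\hd\Big(\Big(\Omega\cap\bigcup\nolimits_j\partial^*P_j\Big)\setminus J\Big)\le\theta\,\hd(J)
\end{equation}
such that the following holds for every $p\in(1,\infty)$, with
$$C_\theta=\exp\big(C\log^2(2/\theta)\big),\qquad C=C(\Omega,p).$$
\begin{itemize}
\item[(a)] Let $u\in GSBD^p(\Omega)$ with $\hd(J_u\setminus J)=0$. For each $j$ there is $a_j(x)=A_jx+b_j$ with $A_j\in\Skew$, $b_j\in\R^d$, such that $(u-a_j)\chi_{P_j}\in GSBV^p(\Omega;\R^d)$ and
\begin{equation}\label{eq:main}
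\begin{split}
(i)&\ \ \Vert\nabla u-A_j\Vert_{L^p(P_j)}\le C_\theta\Vert e(u)\Vert_{L^p(P_j)},\\
(ii)&\ \ \Vert u-a_j\Vert_{L^q(P_j)}\le qC_\theta|P_j|^{\frac1q+\frac1d-\frac1p}\Vert e(u)\Vert_{L^p(P_j)}
\end{split}
\end{equation}
for all $q\in[1,\infty)$ with $\frac1q\ge\frac1p-\frac1d$.
\item[(b)] Let $u\in GSBV^p(\Omega;\R^d)$ with $\hd(J_u\setminus J)=0$. Then the same holds with $A_j\in SO(d)$ and with $\dist(\nabla u,SO(d))$ in place of $e(u)$.
\end{itemize}
\end{theorem}

The partition is independent of $u$ and $p$, and each piece is controlled by its own elastic energy. For $J=\emptyset$ we recover the classical inequalities, so the range $1<p<\infty$ cannot be enlarged (see \cite{Or} for $p=1$). The growth of $C_\theta$ is also optimal, even if the partition may depend on $u$ and only the sum over all pieces is to be estimated.

\begin{theorem}\label{th:lower}
Let $\Omega$ be as above and $p\in(1,\infty)$. There are $c,\theta_0>0$ such that for each $\theta\in(0,\theta_0]$ there is $u\in SBV^p(\Omega;\R^d)\cap L^\infty(\Omega;\R^d)$ with
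$$\Big(\sum\nolimits_j\Vert\nabla u-A_j\Vert^p_{L^p(P_j)}\Big)^{1/p}>\exp\big(c\log^2(1/\theta)\big)\Vert e(u)\Vert_{L^p(\Omega)}$$
for all Caccioppoli partitions satisfying \eqref{eq:cut} with $J=J_u$ and all $A_j\in\R^{d\times d}$. The statement remains true with $\dist(\nabla u,SO(d))$ in place of $e(u)$.
\end{theorem}

We do not determine the best factor in front of $\log^2(1/\theta)$. As an application, Corollary \ref{cor:small} recovers the Korn inequalities of \cite{F1,CFI,CCS} with an exceptional set whose perimeter in $\Omega$ is at most $(1+\theta)\hd(J_u)$, and gives their nonlinear analog.

The planar proof in \cite{F2} rests on a decomposition into John domains \cite{F3}. We use instead sets which satisfy a relative isoperimetric inequality, with cuts along $J$ not counted, and whose boundary has bounded upper density. We call them \emph{regular}.

The paper is organized as follows. Section \ref{sec:pre} collects known results and introduces regular sets. In Section \ref{sec:dec} we decompose a cracked body into regular sets by repeatedly removing a smallest part that is cheap to detach. This is related to expander decomposition and pruning for graphs \cite{KVV,SW}. Section \ref{sec:loc} contains a local estimate on a cube: if the strain is small, regions with different rotations can be separated by a small cut. A level set argument in the manner of Caffarelli and Peral \cite{CP} turns this into rigidity on regular sets. We first prove the local estimate by compactness, and then use the resulting rigidity to prove it again with explicit constants. In Section \ref{sec:main} we prove Theorem \ref{th:main}, passing to the limit as in \cite{F1}, and construct the example for Theorem \ref{th:lower}.

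\section{Preliminaries}\label{sec:pre}

Throughout, $\gamma=\frac{d-1}{d}$, and $\Omega$ and $J$ are as in Theorem \ref{th:main}. Constants $C,c>0$ may change from line to line.

\subsection{Special functions of bounded variation and deformation}

We refer to \cite{AFP,Mag} for sets of finite perimeter and for $SBV$ and $GSBV$, and to \cite{DM} for $GSBD$. The superscript $p$ means that the jump set has finite $\hd$-measure and that $\nabla u$, respectively $e(u)$, lies in $L^p$. The space $GSBV^p$ is a vector space and membership can be checked componentwise \cite[Proposition 2.3]{DFT}.

We write $\partial^*E$ for the essential boundary of $E$, and $E^1$, $E^0$ for its points of density one and zero. If $E,F$ are disjoint sets of finite perimeter, then, up to $\hd$-null sets, $(E\cup F)^1$ is the disjoint union of $E^1$, $F^1$ and $\partial^*E\cap\partial^*F$, and $\partial^*(E\cup F)=\partial^*E\,\triangle\,\partial^*F$. A \emph{Caccioppoli partition} is a countable partition $(P_j)_j$ with $\sum_j\hd(\partial^*P_j)<\infty$. Then $\hd$-almost every point of $\Omega\cap\bigcup_j\partial^*P_j$ lies in exactly two essential boundaries. A sequence of partitions, ordered by volume and with bounded total perimeter, has a subsequence whose sets converge in measure to those of a Caccioppoli partition \cite[Theorems 4.17, 4.19]{AFP}.

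For scalar $v\in BV$ the coarea formula reads $\int_\R\hd(S\cap\partial^*\{v>s\})\,ds=|Dv|(S)$ for Borel sets $S$. For $v\in GSBV^p$ and $S\cap J_v=\emptyset$ it holds with right-hand side $\int_S|\nabla v|$. We also use the following three results.

\begin{theorem}[Ambrosio, see \cite{AFP,DFT}]\label{th:comp}
Let $p>1$ and $v_k\in GSBV^p(\Omega;\R^d)$ with $\Vert v_k\Vert_{L^1}+\Vert\nabla v_k\Vert_{L^p}+\hd(J_{v_k})\le C$. Then, along a subsequence, $v_k\to v\in GSBV^p(\Omega;\R^d)$ a.e.\ and $\nabla v_k\rightharpoonup\nabla v$ in $L^p$. If the $v_k$ are uniformly bounded, then $v\in SBV^p$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.3]{F2}}]\label{th:pwp}
For $w\in GSBV^p(\Omega;\R^d)$ and $\eps>0$ there is $\tilde w\in SBV^p(\Omega;\R^d)$ with $\nabla\tilde w=\nabla w$, $\hd(J_{\tilde w}\setminus J_w)\le\eps$ and $\Vert\tilde w\Vert_{L^\infty}\le C(d)\eps^{-1}\Vert\nabla w\Vert_{L^1}$.
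\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CC}}]\label{th:dens}
For $p>1$ and $u\in GSBD^p(\Omega)$ there are $u_k\in SBV^p(\Omega;\R^d)$ with $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$ and $\hd(J_{u_k}\triangle J_u)\to0$.
\end{theorem}

\subsection{Rigid motions}

To treat the linear and nonlinear cases together, let $\mathcal M$ be the family consisting of $\Skew$ and all sets $t^{-1}(SO(d)-B)$ with $t>0$, $B\in\R^{d\times d}$. If $A\in M\in\mathcal M$ and $t>0$, then $0\in t^{-1}(M-A)\in\mathcal M$. An \emph{$M$-rigid motion} is an affine map with gradient in $M$. Note that $\dist(\nabla u,\Skew)=|e(u)|$.

\begin{theorem}\label{th:class}
Let $M\in\mathcal M$ and let $Q$ be a cube.
\begin{itemize}
\item[(i)] For $1<s<\infty$ and $v\in W^{1,s}(Q;\R^d)$ there is $A\in M$ with $\Vert\nabla v-A\Vert_{L^s(Q)}\le C(d,s)\Vert\dist(\nabla v,M)\Vert_{L^s(Q)}$.
\item[(ii)] If $v\in SBV(Q;\R^d)$, $\hd(J_v)<\infty$ and $\nabla v\in M$ a.e., then $v=\sum_ja_j\chi_{E_j}$ for a Caccioppoli partition $(E_j)_j$ and $M$-rigid motions $a_j$.
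\end{itemize}
\end{theorem}

Part (i) is Korn's inequality and the rigidity estimate of \cite{FJM}, see \cite{CDM} for general $s$. Part (ii) is \cite[Theorems 1.1 and A.1]{CGP}. In both parts, $t^{-1}(SO(d)-B)$ is reduced to $SO(d)$ by considering $Bx+tv(x)$.

Two different rigid motions can be close to each other only near a set of codimension two.

\begin{lemma}\label{lem:tube}
Let $a,a'$ be $M$-rigid motions, $M\in\mathcal M$, let $B$ be a ball of radius $R$, $\mu=\sup_B|a-a'|$ and $L\ge2$. Then $Z=\{x\in B:|a(x)-a'(x)|<\mu/L\}$ satisfies $\hd(\partial^*Z)\le C(d)R^{d-1}/L$.
\end{lemma}

\Proof The matrix $A=\nabla(a-a')$ is skew symmetric, or a multiple of $O'(O-{\rm Id})$ with $O,O'\in SO(d)$. In both cases its two largest singular values are equal, say to $\sigma$. If $Z\ne\emptyset$, then $0<\mu\le\mu/L+2\sigma R$, so $0<\mu\le4\sigma R$. For $x,x'\in Z$ we get $|A(x-x')|\le8\sigma R/L$. Hence the convex set $Z$ lies in a box with two sides of length $8R/L$ and all others of length $2R$. Its perimeter is at most that of the box. \eop

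\subsection{Regular sets}

For disjoint sets $E,F$ and a set $P$, all of finite perimeter, we define
$$I(E,F)=\hd\big((\partial^*E\cap\partial^*F)\setminus J\big),\qquad\Gamma(P)=\partial^*P\cup(J\cap P^1).$$
Thus $I(E,F)$ is the area of the uncracked interface between $E$ and $F$. It is additive in each argument, and $I(P\cap E,P\setminus E)=\hd((P^1\cap\partial^*E)\setminus J)$.

\begin{definition}\label{def:reg}
{\normalfont Let $K\ge2$. A set $P\subset\Omega$ of finite perimeter with $|P|>0$ is \emph{$K$-regular} if
\begin{align}
\min\{|F|,|P\setminus F|\}^\gamma&\le K\,I(F,P\setminus F)&&\text{for all $F\subset P$ of finite perimeter},\label{eq:iso}\\
\hd(\Gamma(P)\cap B_r(x))&\le Kr^{d-1}&&\text{for all }x\in\R^d,\ r>0.\label{eq:upper}
\end{align}
A function $u\in GSBV^p(\Omega;\R^d)$ is \emph{admissible on $P$} if $\hd((J_u\cap P^1)\setminus J)=0$.}
\end{definition}

These notions are invariant under scaling. If $u$ is admissible on $P$, then $u\chi_P$, extended by zero, is a $GSBV^p$ function whose jump set lies in $\Gamma(P)$ up to a null set. The next lemma is the classical consequence of an isoperimetric inequality, cf.\ \cite{Maz}.

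\begin{lemma}\label{lem:basic}
Let $P$ satisfy \eqref{eq:iso}.
\begin{itemize}
\item[(i)] For $x\in P^1$ and $r>0$ we have $|P\cap B_r(x)|\ge\min\{\frac12|P|,(\frac{r}{dK})^d\}$. Moreover, $\diam P^1\le2dK|P|^{1/d}$.
\item[(ii)] If $u\in GSBV^p(\Omega;\R^d)$ is admissible on $P$, there is $b\in\R^d$ such that
$$\Vert u-b\Vert_{L^q(P)}\le C(d)Kq\,|P|^{\frac1q+\frac1d-\frac1p}\Vert\nabla u\Vert_{L^p(P)}$$
for all $q\in[1,\infty)$ with $\frac1q\ge\frac1p-\frac1d$.
\end{itemize}
\end{lemma}

\Proof (i) The function $m(r)=|P\cap B_r(x)|$ is positive and satisfies $\min\{m,|P|-m\}^\gamma\le Km'$ a.e. So $m^{1/d}$ grows at rate at least $1/(dK)$ until $m=|P|/2$. After that, $(|P|-m)^{1/d}$ decreases at least at this rate until it vanishes.

(ii) By H\"older's inequality we may assume $q\gamma\ge1$. Let $b_i$ be a median of $u_i$ on $P$ and $v=\min\{(u_i-b_i)^\pm,k\}$ for $k>0$. Minkowski's inequality, \eqref{eq:iso} and the coarea formula give
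$$\Vert v\Vert_{L^q(P)}^{q\gamma}\le\int_0^\infty|P\cap\{v^{q\gamma}>s\}|^\gamma ds\le K\int_P|\nabla v^{q\gamma}|\le Kq\Vert v\Vert_{L^q(P)}^{q\gamma-1}\Vert\nabla u\Vert_{L^r(P)},$$
where $\frac1r=\frac1q+\frac1d$. As $r\le p$, we conclude by H\"older's inequality and $k\to\infty$. \eop

\section{Decomposition into regular sets}\label{sec:dec}

All sets in this section are subsets of $\Omega$ of finite perimeter. We work with the surface energy
$$G(E)=\hd(\Omega\cap\partial^*E)+2\hd(J\cap E^1).$$
We have $G(\Omega)=2\hd(J)$ and, for disjoint $E,F$,
\begin{equation}\label{eq:add}
G(E)+G(F)=G(E\cup F)+2I(E,F).
\end{equation}

\begin{lemma}\label{lem:lsc}
The functional $G$ is lower semicontinuous with respect to convergence in measure. For fixed $V$, so is $E\mapsto I(E,V\setminus E)$ on the subsets of $V$.
\end{lemma}

\Proof Up to a set of measure $\eps$, $J$ is a finite disjoint union of compact sets $\Sigma_i$, each contained in the boundary of a bounded open $C^1$ set $S_i$. Choose disjoint small neighborhoods $U_i\subset\Omega$ of $\Sigma_i$ which are finite unions of balls. Then $U=\bigcup_iU_i$ and $S=\bigcup_i(S_i\cap U_i)$ satisfy $\hd(J\triangle(U\cap\partial^*S))\le2\eps$. Replacing $J$ by $U\cap\partial^*S$ changes $G$ by at most $4\eps$, and the resulting functional is
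$$\sup_{\varphi\in C_c(U;[0,1])}\Big(\int_\Omega(1-\varphi)\,d|D\chi_E|+\int_\Omega\varphi\,d|D\chi_{E\cap S}|+\int_\Omega\varphi\,d|D\chi_{E\setminus S}|\Big).$$
This is lower semicontinuous. Hence so is $G$, being a uniform limit of such functionals. The second claim follows from \eqref{eq:add}. \eop

\begin{theorem}\label{th:dec}
Let $\theta\in(0,1]$ and $K=C(\Omega)\theta^{-d-1}$ with $C(\Omega)$ large enough. For every $\sigma>0$ there is a finite partition $P_0,P_1,\dots,P_m$ of $\Omega$ such that $|P_0|\le\sigma$, the sets $P_1,\dots,P_m$ are $K$-regular, and
$$\sum\nolimits_{i<j}I(P_i,P_j)\le\theta\,\hd(J).$$
\end{theorem}

\Proof Let $\psi(v)=v^\gamma-v|\Omega|^{\gamma-1}$ for $0\le v\le|\Omega|$. By the relative isoperimetric inequality in $\Omega$,
$$0\le\psi(|E|)\le\min\{|E|,|\Omega\setminus E|\}^\gamma\le C_\Omega G(E).$$
Set $\lambda=\theta/2$ and $\eta=\lambda/(4+4C_\Omega)$. For $E\subset V$ let
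$$D_V(E)=\eta\,G(E)+\eta\,\psi(|E|)-I(E,V\setminus E).$$
We call $E$ \emph{detachable from $V$} if $|E|>0$ and $D_V(E)\ge0$. In this case
\begin{equation}\label{eq:det}
I(E,V\setminus E)\le\tfrac\lambda4G(E).
\end{equation}
Every $V$ with $|V|>0$ is detachable from itself.

\step{Step I (Smallest detachable sets are regular):} Suppose that $P$ has minimal volume among the sets detachable from $V$. Write $D=D_V$. Let $F\subset P$ and $F'=P\setminus F$ both have positive measure, so that $D(F),D(F')<0\le D(P)$. By \eqref{eq:add},
\begin{equation}\label{eq:split}
D(F)+D(F')-D(P)=\eta\big(|F|^\gamma+|F'|^\gamma-|P|^\gamma\big)-2(1-\eta)I(F,F').
\end{equation}
By concavity, the bracket is at least $(2-2^\gamma)\min\{|F|,|F'|\}^\gamma$. This gives \eqref{eq:iso} with constant $C/\eta$.

Next let $B$ be a ball of radius $r$ with $|B|<|P|$ and $|P\cap B|>0$. Put $F=P\cap B$ and $s=\hd(\partial B)$. The set $V\cap B$ is not detachable, so $G(V\cap B)\le s/\eta$. From \eqref{eq:split} we get $D(F)\ge-2I(F,F')\ge-2s$, and therefore $I(F,V\setminus F)\le\frac\lambda4G(F)+2s$. Using \eqref{eq:add} once more,
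$$G(F)\le G(V\cap B)+2I(F,V\setminus F)\le s/\eta+\tfrac14G(F)+4s.$$
Thus $\hd(\Gamma(P)\cap B)\le G(F)+\hd(\partial\Omega\cap B)\le Cr^{d-1}/\eta$. By Lemma \ref{lem:basic}(i), $\Gamma(P)$ is covered by $C\eta^{-d}$ balls of volume $|P|/2$. So \eqref{eq:upper} holds for balls of all sizes with constant $C\eta^{-d-1}$, and $P$ is $K$-regular.

\step{Step II (Existence of a smallest detachable set):} Fix $t>0$. Given $V$, let $V'$ minimize
$$\lambda G(U)+I(U,V\setminus U)+t^{-1}|V\setminus U|$$
among $U\subset V$. A minimizer exists by Lemma \ref{lem:lsc}. Comparison with $U=V$ gives
\begin{equation}\label{eq:drop1}
I(V',V\setminus V')+t^{-1}|V\setminus V'|\le\lambda\big(G(V)-G(V')\big).
\end{equation}
Comparison with $U=V'\setminus E$ for $E\subset V'$, together with \eqref{eq:add}, gives
$$\lambda G(E)\le(1+2\lambda)I(E,V'\setminus E)+t^{-1}|E|.$$
If $E$ is detachable from $V'$, then \eqref{eq:det} yields $\lambda G(E)\le2|E|/t$. By the relative isoperimetric inequality,
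$$|E|\ge v_0:=\min\big\{\tfrac12|\Omega|,(\lambda t/(2C_\Omega))^d\big\}.$$
Also $G(E)\le2G(V')$ by \eqref{eq:add} and \eqref{eq:det}. Finally,
$$D_{V'}(E)=\eta G(V')-\eta G(V'\setminus E)-(1-2\eta)I(E,V'\setminus E)+\eta\psi(|E|)$$
is upper semicontinuous. Hence, if $|V'|>0$, there is a set $P$ of minimal volume detachable from $V'$. By \eqref{eq:add} and \eqref{eq:det},
\begin{equation}\label{eq:drop2}
I(P,V'\setminus P)\le\lambda\big(G(V')-G(V'\setminus P)\big).
\end{equation}

\step{Step III (Iteration):} Start with $V=\Omega$, pass to $V'$, remove $P$, and repeat with $V'\setminus P$ in place of $V$. Since $|P|\ge v_0$, only a null set is left after finitely many steps. Let $P_1,\dots,P_m$ be the removed regular sets and $P_0$ the rest of $\Omega$. Summing \eqref{eq:drop1} and \eqref{eq:drop2} over all steps, we find
$$\sum\nolimits_{i<j}I(P_i,P_j)+t^{-1}|P_0|\le\lambda G(\Omega)=\theta\,\hd(J).$$
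It remains to choose $t$ small. \eop

To apply Theorem \ref{th:dens} we need that regularity survives a small enlargement of the crack.

\begin{lemma}\label{lem:prune}
Let $P$ be $K$-regular and let $J_k$ be Borel sets with $\hd(J_k\setminus J)\to0$. For large $k$ there are $C(d)K$-regular sets $P_k\subset P$ with $J_k\cap P_k^1\subset J$ and $|P\setminus P_k|\to0$.
\end{lemma}

\Proof Covering $J_k\setminus J$ by balls, we find open sets $\omega_k\supset J_k\setminus J$ whose perimeter and volume tend to zero. Let $W_k$ minimize $I(W,P\setminus W)$ among the sets with $P\cap\omega_k\subset W\subset P$ and $|W|\le\frac34|P|$. It exists by \eqref{eq:add} and Lemma \ref{lem:lsc}. Put $P_k=P\setminus W_k$. Then $P_k^1\cap\omega_k=\emptyset$ and $I(W_k,P_k)\to0$, so $|W_k|\to0$ by \eqref{eq:iso}.

Let $k$ be so large that $|W_k|\le|P|/4$. For $F\subset P_k$ with $|F|\le|P|/2$, comparison with $W_k\cup F$ gives
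\begin{equation}\label{eq:hull}
I(F,W_k)\le I(F,P_k\setminus F).
\end{equation}
Thus $|F|^\gamma\le KI(F,P\setminus F)\le2KI(F,P_k\setminus F)$, which proves \eqref{eq:iso} for $P_k$.

Up to a null set, $\Gamma(P_k)\setminus\Gamma(P)\subset(\partial^*P_k\cap\partial^*W_k)\setminus J$. The part of the latter set in a ball $B$ has measure at most $\hd(\partial B)$. For $|B|\le|P|/2$ this follows from \eqref{eq:hull} with $F=P_k\cap B$. For larger balls it holds for large $k$ since $I(W_k,P_k)\to0$. This proves \eqref{eq:upper}. \eop

\section{The local estimate on a cube and rigidity on regular sets}\label{sec:loc}

The aim of this section is the following estimate.

\begin{theorem}\label{th:reg}
Let $1<p<\infty$, $M\in\mathcal M$, and let $u\in GSBV^p(\Omega;\R^d)$ be admissible on a $K$-regular set $P$. Then, with $C=C(d,p)$,
$$\min_{A\in M}\Vert\nabla u-A\Vert_{L^p(P)}\le\exp(C\log^2K)\,\Vert\dist(\nabla u,M)\Vert_{L^p(P)}.$$
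\end{theorem}

We derive it from a separation property on the unit cube $Q=(0,1)^d$.

\begin{definition}\label{def:sep}
{\normalfont Let $1<q<\infty$, $N\ge2$ and $0<\delta\le1$. We say that \emph{$S_q(N,\delta)$ holds} if the following is true. Let $0\in M\in\mathcal M$ and let $w\in GSBV^q(Q;\R^d)$ satisfy
$$\Vert\nabla w\Vert_{L^q(Q)}\le1,\qquad\hd(J_w)\le N,\qquad\Vert\dist(\nabla w,M)\Vert_{L^q(Q)}\le\delta.$$
Let $X,Y\subset\R^{d\times d}$ be closed with $\dist(X,Y)\ge1/N$. Then there is a set $F\subset Q$ of finite perimeter such that each of the quantities
\begin{equation}\label{eq:sep}
\hd\big((Q\cap\partial^*F)\setminus J_w\big),\qquad|\{\nabla w\in X\}\setminus F|,\qquad|\{\nabla w\in Y\}\cap F|
\end{equation}
is at most $1/N$.}
\end{definition}

The property becomes stronger as $N$ grows. By Theorem \ref{th:pwp} with $\eps=1/(2N)$, it follows from $S_q(2N,\delta)$ for functions bounded by $C(d)N$. In the proofs of Lemma \ref{lem:qual} and Proposition \ref{prop:quant} we therefore assume $w\in SBV^q(Q;\R^d)$ and $\Vert w\Vert_{L^\infty}\le C(d)N$.

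\subsection{Separation by compactness}

\begin{lemma}\label{lem:qual}
For all $q>1$ and $N\ge2$ there is $\delta>0$ such that $S_q(N,\delta)$ holds.
\end{lemma}

\Proof Otherwise there are $w_n,M_n,X_n,Y_n$ as in Definition \ref{def:sep}, with $\dist(\nabla w_n,M_n)\to0$ in $L^q$, for which no set $F$ exists. We pass to subsequences without relabeling. After multiplying the data on the left by rotations, either $M_n=\Skew$ for all $n$, or $M_n=t_n^{-1}(SO(d)-{\rm Id})$ with $t_n\to t\in[0,\infty]$. By Theorem \ref{th:comp}, $w_n\to w\in SBV^q$ in measure and $g_n:=(\nabla w_n-\nabla w)\chi_Q\rightharpoonup0$ in $L^q$.

\step{Step I (Strong convergence):} Fix $s\in(1,q)$. We show $g_n\to0$ in $L^s$. As in \cite{Kr}, we first compare $g_n$ with the gradient of a Sobolev function. Choose $\eps_n\to0$ with $|\{|w_n-w|\ge\eps_n\}|\to0$. Let $v_n$ be the componentwise truncation of $w_n-w$ at level $\eps_n$, extended by zero to $\R^d$. The measure $\nu_n=g_n\,dx-Dv_n$ satisfies
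$$|\nu_n|(\R^d)\le\int_{\{|w_n-w|\ge\eps_n\}}|g_n|+C\eps_n\hd(J_{w_n}\cup J_w\cup\partial Q)\to0.$$
Let $\Pi=\nabla\Delta^{-1}{\rm div}$ be the projection onto gradients. The operator ${\rm Id}-\Pi$ is bounded on $L^q$, is of weak type $(1,1)$ (see \cite{St}), and annihilates gradients of test functions. Applying it to mollifications of $g_n\,dx=Dv_n+\nu_n$, we see that $g_n-\Pi g_n\to0$ in measure, and hence in $L^s(Q)$. Write $\Pi g_n=\nabla\zeta_n$.

Let $Q'\subset Q$ be a cube and $B$ the mean of $\nabla w$ on $Q'$. We have
$$\dist(B+\nabla\zeta_n,M_n)\le\dist(\nabla w_n,M_n)+|\nabla\zeta_n-g_n|+|\nabla w-B|,$$
and the mean of $\nabla\zeta_n$ on $Q'$ tends to zero. Theorem \ref{th:class}(i) for $Bx+\zeta_n(x)$ thus gives
$$\limsup\nolimits_n\Vert g_n\Vert_{L^s(Q')}\le C\Vert\nabla w-B\Vert_{L^s(Q')}.$$
Summing the $s$-th powers over a grid and refining the grid proves the claim.

It follows that $\dist(\nabla w,M_n)\to0$ a.e. The elements of $t_n^{-1}(SO(d)-{\rm Id})$ satisfy $\xi+\xi^T=-t_n\xi^T\xi$ and $|\xi|\le C/t_n$. So $\nabla w\in t^{-1}(SO(d)-{\rm Id})$ a.e.\ if $0<t<\infty$, and $\nabla w\in\Skew$ a.e.\ in all other cases. By Theorem \ref{th:class}(ii), $w=\sum_ja_j\chi_{E_j}$ with pairwise different rigid motions $a_j$. Let $A_j=\nabla a_j$.

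\step{Step II (Construction of the cut):} Let $Z$ be the union of $\bigcup_{j>m}E_j$ and of the sets given by Lemma \ref{lem:tube} for the pairs $a_i,a_j$, $i<j\le m$, on a ball containing $Q$. Choosing first $m$ and then $L$ large, we achieve $\hd(\partial^*Z)+|Z|\le1/(2N)$. There is $\tau>0$ with $|a_i-a_j|\ge3\tau$ on $Q\setminus Z$ for $i<j\le m$. We may assume that $\mathcal X=\{j\le m:\dist(A_j,X_n)<1/(2N)\}$ is independent of $n$. Define
$$\varphi_n=\min\big(\{3\tau\}\cup\{|w_n-a_j|:j\in\mathcal X\}\big).$$
On $E_j\setminus Z$, $\varphi_n$ converges in measure to $0$ if $j\in\mathcal X$ and to $3\tau$ otherwise. Hence $T_n=\{\tau<\varphi_n<2\tau\}\setminus Z$ satisfies $|T_n|\to0$. Since $\nabla\varphi_n$ is bounded in $L^q$, also $\int_{T_n}|\nabla\varphi_n|\to0$. By the coarea formula there are $s_n\in(\tau,2\tau)$ such that $F_n=\{\varphi_n<s_n\}\setminus Z$ has finite perimeter and
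$$\hd\big((Q\cap\partial^*F_n)\setminus J_{w_n}\big)\le\hd(\partial^*Z)+o(1).$$
By Step I, $|\nabla w_n-A_j|<1/(2N)$ on each $E_j$ outside a set of total measure $o(1)$. So the other two quantities in \eqref{eq:sep} are at most $|Z|+o(1)$. For large $n$ this is a contradiction. \eop

\subsection{From separation to rigidity}

\begin{proposition}\label{prop:level}
Let $1<q<p<\infty$. There is $\kappa=\kappa(d,p,q)\ge1$ with the following property. If $N\ge K^\kappa$ and $S_q(N,\delta)$ holds, then the estimate of Theorem \ref{th:reg} holds with constant $N/\delta$.
\end{proposition}

\Proof By scaling we assume $|P|=1$. Since $K\ge2$, any requirement $N\ge CK^C$ with $C=C(d,p,q)$ is met for $\kappa$ large. Let $A\in M$ and set
$$f=|\nabla u-A|\chi_P,\qquad g=\dist(\nabla u,M)\chi_P.$$
Norms are taken over $\R^d$. Suppose that $t>0$ and an open cube $Q'$ of side $\ell$ satisfy
\begin{equation}\label{eq:avg}
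\int_{Q'}f^q\le t^q\ell^d,\qquad\int_{Q'}g^q\le(\delta t)^q\ell^d.
\end{equation}
We rescale $Q'$ to $Q$ and apply $S_q(N,\delta)$ to $t^{-1}(u-Ax)\chi_P$ and $t^{-1}(M-A)$. The bound on the jump set follows from \eqref{eq:upper}. For closed sets $X,Y$ with $\dist(X,Y)\ge t/N$ we obtain, after intersecting with $P$, a set $F\subset P\cap Q'$ with
\begin{equation}\label{eq:F}
\begin{split}
&\hd\big((Q'\cap P^1\cap\partial^*F)\setminus J\big)\le\ell^{d-1}/N,\\
&|(P\cap Q'\cap\{\nabla u\in X\})\setminus F|\le\ell^d/N,\qquad|F\cap\{\nabla u\in Y\}|\le\ell^d/N.
\end{split}
\end{equation}

\step{Step I (A reverse H\"older inequality):} Let $\Lambda=4(8dK)^d$. We claim that for every $A\in M$
\begin{equation}\label{eq:rev}
\Vert f\Vert_{L^p}\le C\Lambda\big(\Vert f\Vert_{L^q}+\delta^{-1}\Vert g\Vert_{L^p}\big).
\end{equation}
Let $t>t_0:=20^d\Vert f\Vert_{L^q}$. Almost every point of $\{f>\Lambda t\}$ is the center of a largest cube on which the mean of $f^q$ equals $t^q$. By Vitali's lemma there are disjoint cubes $Q_i$ of this kind such that the concentric cubes $5Q_i$ cover almost all of $\{f>\Lambda t\}$. The cube $Q'=10Q_i$ satisfies the first condition in \eqref{eq:avg}, and $|Q'|\le\frac12$ because $t>t_0$.

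Suppose it also satisfies the second condition. Take $F$ as in \eqref{eq:F} for $X=\{\xi:|\xi-A|\ge\Lambda t\}$ and $Y=\{\xi:|\xi-A|\le\Lambda t/2\}$. By Chebyshev's inequality, $|F|\le(N^{-1}+2\Lambda^{-1})\ell^d\le3\ell^d/\Lambda$. For $s\in[\ell/2,\ell]$ let $m(s)$ be the measure of the part of $F$ in the concentric cube of side $s$. By \eqref{eq:iso},
$$m(s)^\gamma\le K\big(\ell^{d-1}/N+2m'(s)\big)\quad\text{for a.e. }s.$$
If $m(\ell/2)^\gamma>2K\ell^{d-1}/N$, then $m^\gamma\le4Km'$ on $(\ell/2,\ell)$. This gives $|F|\ge(\ell/(8dK))^d=4\ell^d/\Lambda$, a contradiction. Hence $m(\ell/2)\le2K\ell^d/N$, and so
$$|\{f>\Lambda t\}\cap5Q_i|\le CKN^{-1}|Q_i|.$$

Let $\mathsf M$ be the uncentered maximal operator over cubes. Every $Q_i$ lies in $\{\mathsf M(f^q)\ge t^q\}$. Those for which the second condition in \eqref{eq:avg} fails lie in $\{\mathsf M(g^q)\ge(\delta t)^q\}$. Therefore
$$|\{f>\Lambda t\}|\le CKN^{-1}|\{\mathsf M(f^q)\ge t^q\}|+5^d|\{\mathsf M(g^q)\ge(\delta t)^q\}|.$$
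We multiply by $p\Lambda^pt^{p-1}$ and integrate, using $|\{f>\Lambda t\}|\le1$ for $t\le t_0$. Since $\mathsf M$ is bounded on $L^{p/q}$,
$$\Vert f\Vert_{L^p}^p\le(\Lambda t_0)^p+C\Lambda^p\big(KN^{-1}\Vert f\Vert^p_{L^p}+\delta^{-p}\Vert g\Vert^p_{L^p}\big).$$
As $\Vert f\Vert_{L^p}<\infty$, the term containing it can be absorbed for $\kappa$ large. This proves \eqref{eq:rev}.

\step{Step II (Choice of the matrix):} Let $A_0\in M$ minimize $\Vert\nabla u-A\Vert_{L^p(P)}$ and let $t$ be the minimum. We may assume $\Vert g\Vert_{L^p}<\delta t$. By Lemma \ref{lem:basic}(i), $P^1$ lies in a cube $Q'$ of side $5dK$, and \eqref{eq:avg} holds with $A=A_0$. By \eqref{eq:F} and \eqref{eq:iso},
$$\min\big\{|P\cap\{\nabla u\in X\}|,\ |P\cap\{\nabla u\in Y\}|\big\}\le CK^d/N<\tfrac12$$
whenever $\dist(X,Y)\ge t/N$. Let $B$ be a matrix of medians of the entries of $\nabla u$ on $P$. We take $X=\{\pm(\xi_{ik}-B_{ik})\ge t/N\}$ and $Y=\{\pm(\xi_{ik}-B_{ik})\le0\}$. This shows that $|\nabla u-B|\le dt/N$ outside a subset of $P$ of measure $CK^d/N$. Moreover $|B-A_0|\le Ct$ by Chebyshev's inequality, so H\"older's inequality gives
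$$\Vert\nabla u-B\Vert_{L^q(P)}\le C(K^d/N)^{\frac1q-\frac1p}\,t.$$
Let $A\in M$ be nearest to $B$. Then $|\nabla u-A|\le2|\nabla u-B|+g$ on $P$, and \eqref{eq:rev} yields
$$t\le\Vert\nabla u-A\Vert_{L^p(P)}\le C\Lambda\big((K^d/N)^{\frac1q-\frac1p}\,t+\delta^{-1}\Vert g\Vert_{L^p}\big).$$
For $\kappa$ large we conclude $t\le N\delta^{-1}\Vert g\Vert_{L^p}$. \eop

Together with Lemma \ref{lem:qual}, this proves Theorem \ref{th:reg} with some finite constant $C(d,p,K)$. We now use that fact, for one fixed value of $K$, to make Lemma \ref{lem:qual} quantitative.

\subsection{Separation with explicit constants}

\begin{proposition}\label{prop:quant}
For $q>1$ there is $C_*=C_*(d,q)$ such that $S_q(N,\delta)$ holds with $\delta=\exp(-C_*\log^2N)$ for all $N\ge2$.
\end{proposition}

The idea is to decompose the cube into nearly rigid pieces and to remove the places where two pieces could act as a hinge. The rotation then changes very little along any chain of at most $N^3$ pieces, and we can cut along a level set of the chain distance.

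\smallskip

\Proof Constants $C,c$ depend only on $d$ and $q$, and not on $C_*$. We may assume that $N$ is a large integer. Let $w,M,X,Y$ be as in Definition \ref{def:sep}, with a fixed Borel representative of $w$. Set
$$n=N^3,\qquad L=n^{4d},\qquad\rho=\delta^{1/2},\qquad\tau=\rho^{1-1/q}.$$
Then $\rho\le\tau$, and $\rho\le1/n$ for $C_*$ large.

\step{Step I (Nearly rigid pieces):} Apply Theorem \ref{th:dec} with $\Omega=Q$, $J=J_w$, $\theta=1$ and $\sigma=\rho$. The sets $P_j$, $j\ge1$, are $K(d)$-regular and $\sum_j\hd(\partial^*P_j)\le CN$. We replace $P_j$ by $P_j^1$, put $r_j=\diam P_j$, and order the sets so that $r_1\ge r_2\ge\dots$. By Lemma \ref{lem:basic}(i) and the isoperimetric inequality,
\begin{equation}\label{eq:fat}
\begin{split}
&|P_j\cap B_r(x)|\ge cr^d\quad\text{for }x\in P_j,\ r\le r_j,\\
&\sum\nolimits_jr_j^{d-1}\le CN,\qquad\sum\nolimits_{r_j<r}|P_j|\le CNr\quad\text{for }r>0.
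\end{split}
\end{equation}
By Lemma \ref{lem:qual}, Proposition \ref{prop:level} with the exponents $\frac{1+q}2<q$, and Lemma \ref{lem:basic}(ii), there are $M$-rigid motions $a_j$ with gradients $A_j$ such that
\begin{equation}\label{eq:near}
\sum\nolimits_j\int_{P_j}\big(|\nabla w-A_j|^q+|w-a_j|^q\big)\le C\delta^q.
\end{equation}
In particular, $\sum_j|A_j|^q|P_j|\le C$.

\step{Step II (Removal of hinges):} Let $B_j$ be an open ball of radius $2n^2r_j$ centered at a point of $P_j$. For $i<j$ put
$$\mu_{ij}=\sup\nolimits_{B_j}|a_i-a_j|,\qquad Z_{ij}=\{x\in B_j:|a_i(x)-a_j(x)|<\mu_{ij}/L\}.$$
Let $Z$ be the union of the sets $Z_{ij}$ over all $i<j$ with $P_i\cap B_j\ne\emptyset$. For given $j$ there are at most $Cn^{2d}$ such indices $i$, by \eqref{eq:fat}. Lemma \ref{lem:tube} and the isoperimetric inequality give
\begin{equation}\label{eq:Z}
\hd(\partial^*Z)\le Cn^{4d-2}N/L\le1/n,\qquad|Z|\le C/n.
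\end{equation}
By \eqref{eq:near} and the coarea formula there is $\tau'\in(\tau,2\tau)$ such that the sets $E_j=(P_j\cap\{|w-a_j|<\tau'\})\setminus Z$ have finite perimeter and
\begin{equation}\label{eq:Ej}
\sum\nolimits_j\hd\big((Z^0\cap\partial^*E_j)\setminus J_w\big)\le CN+C\delta/\tau\le CN.
\end{equation}
Call $j$ \emph{active} if $E_j\ne\emptyset$, $r_j\ge\rho$ and $|A_j|\le\tau/\rho$. Let $S$ be the part of $Q\setminus Z$ not covered by the sets $E_j$ with active $j$. By \eqref{eq:fat} and \eqref{eq:near},
\begin{equation}\label{eq:S}
|S|\le\rho+C\delta/\tau+CN\rho+C(\rho/\tau)^q\le CN\rho.
\end{equation}

\step{Step III (Short chains are rigid):} Equip $\R^d\times\R^d$ with the norm $|x|/\rho+|z|/\tau$ and let $R_j=\{(x,w(x)):x\in E_j\}$. Consider the complete graph on the active indices, where the edge between $i$ and $j$ has length $1+\dist(R_i,R_j)$. We claim that if two indices $j_0,j_k$ with $r_{j_0},r_{j_k}\ge1/n$ have graph distance less than $n$, then
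\begin{equation}\label{eq:chain}
|A_{j_0}-A_{j_k}|<1/(3N).
\end{equation}

Take a simple path $j_0,\dots,j_k$ of length less than $n$, so that $k<n$. For each of its edges $(i,i')$ there are $x\in E_i$ and $x'\in E_{i'}$ with $|x-x'|<n\rho$ and $|w(x)-w(x')|<n\tau$. We call $x$ the \emph{link} of this edge. It lies outside $Z$, is within distance $n\rho$ of $P_i$ and $P_{i'}$, and satisfies
\begin{equation}\label{eq:link}
|a_i(x)-a_{i'}(x)|\le4\tau+n\tau+|A_{i'}|\,n\rho\le3n\tau.
\end{equation}
Suppose that all vertices lying strictly between a vertex $j$ and a given edge of the path have index larger than $j$. The corresponding pieces have diameter at most $r_j$, and $\rho\le r_j$. So the link of that edge is within distance $n(n+1)r_j$ of the center of $B_j$. Consequently,
\begin{equation}\label{eq:loc}
\text{the link lies in $B_j$, and both pieces of the edge meet $B_j$.}
\end{equation}

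A \emph{bridge} is a subpath with at least one edge whose interior vertices all have larger index than both endpoints. We show by induction on $m$ that a bridge with endpoints $i<j$ and fewer than $2^m$ edges satisfies
\begin{equation}\label{eq:bridge}
\mu_{ij}\le\beta_m:=3n\tau\,(nL)^m.
\end{equation}
For $m=0$ there is nothing to prove. For $m\ge1$ choose a middle edge of the bridge, with fewer than $2^{m-1}$ edges on either side, and let $x$ be its link. Walk from this edge to one endpoint. Mark the first vertex, and every vertex whose index is smaller than all those met before. The last marked vertex is the endpoint. Two consecutive marked vertices $i''>i'$ bound a bridge with fewer than $2^{m-1}$ edges, and $x\in B_{i''}$ by \eqref{eq:loc}. Hence $|a_{i'}(x)-a_{i''}(x)|\le\beta_{m-1}$. Doing this on both sides and adding \eqref{eq:link}, we obtain
$$|a_i(x)-a_j(x)|\le n\beta_{m-1}.$$
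By \eqref{eq:loc} we also have $x\in B_j$ and $P_i\cap B_j\ne\emptyset$. Since $x\notin Z$, it follows that $x\notin Z_{ij}$. Thus $\mu_{ij}\le Ln\beta_{m-1}=\beta_m$, which proves \eqref{eq:bridge}.

Now cut the path at all vertices with index at most $\max\{j_0,j_k\}$. This gives fewer than $n$ bridges, whose endpoints $i<j$ satisfy $r_j\ge1/n$. For each of them, $|A_i-A_j|\le\sqrt d\,\mu_{ij}/(2n^2r_j)\le\sqrt d\,\mu_{ij}/n$. With $m=\lceil\log_2n\rceil$ we get
$$|A_{j_0}-A_{j_k}|\le\sqrt d\,\beta_m\le\exp(C\log^2N)\,\tau.$$
Since $\tau=\delta^{(q-1)/(2q)}$, this implies \eqref{eq:chain} for $C_*$ large.

\step{Step IV (Construction of the cut):} Let $\mathcal X$ be the set of active $j$ with $r_j\ge1/n$ and $\dist(A_j,X)\le1/(3N)$. Define $\mathcal Y$ in the same way with $Y$. For active $j$, let $h_j$ be the minimum of $n$ and the graph distance from $j$ to $\mathcal X$. Then $h_j=0$ on $\mathcal X$, and $h_j=n$ on $\mathcal Y$ by \eqref{eq:chain}. The function
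$$h(\xi)=\min\Big\{n,\ \min_{j\text{ active}}\big(h_j+\dist(\xi,R_j)\big)\Big\}$$
is $1$-Lipschitz on $\R^d\times\R^d$. Since $h_j\le h_i+1+\dist(R_i,R_j)$, it satisfies $h_j-1\le h\le h_j$ on $R_j$. The function $\varphi_0(x)=h(x,w(x))$ lies in $SBV(Q)$, jumps only on $J_w$, and has $|\nabla\varphi_0|\le1/\rho+|\nabla w|/\tau$. Define
$$\varphi=h_j\ \text{ on $E_j$ for active $j$},\qquad\varphi=\varphi_0\ \text{ on }S,\qquad\varphi=n\ \text{ on }Q\cap Z.$$
Outside $Z$ we have $0\le\varphi-\varphi_0\le1$. So the jumps of $\varphi$ in $Z^0\setminus J_w$ have height at most one and lie on $\bigcup_j\partial^*E_j$. By \eqref{eq:Z}, \eqref{eq:Ej} and \eqref{eq:S},
$$|D\varphi|(Q\setminus J_w)\le\frac{|S|}\rho+\frac{|S|^{1-1/q}}\tau+CN+n\,\hd(\partial^*Z)\le CN.$$
By the coarea formula there is $s\in(0,n)$ such that $F=\{\varphi<s\}$ has finite perimeter and $\hd((Q\cap\partial^*F)\setminus J_w)\le CN/n\le1/N$.

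The set $F$ contains $E_j$ for $j\in\mathcal X$ and is disjoint from $E_j$ for $j\in\mathcal Y$. So the other two sets in \eqref{eq:sep} lie in the union of $S$, $Z$, the pieces with $r_j<1/n$, and the sets $P_j\cap\{|\nabla w-A_j|>1/(3N)\}$. This union has measure at most $C(N\rho+N/n+N\delta)\le1/N$. \eop

\noindent{\em Proof of Theorem \ref{th:reg}.} Combine Propositions \ref{prop:level} and \ref{prop:quant} with $q=\frac{1+p}2$ and $N=K^\kappa$. \eop

\section{Proof of the main results and application}\label{sec:main}

\subsection{Proof of Theorem \ref{th:main}}

Apply Theorem \ref{th:dec} with $\sigma=1/k$ and order each of the resulting partitions by volume. Their total perimeters in $\Omega$ are at most $2(1+\theta)\hd(J)$. Hence a subsequence converges to a Caccioppoli partition $(P_j)_j$, which does not depend on $u$ or $p$. By Lemma \ref{lem:lsc} and Fatou's lemma, $\sum_jI(P_j,\Omega\setminus P_j)\le2\theta\hd(J)$. This is \eqref{eq:cut}.

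Fix $j$ with $|P_j|>0$. The remainder sets in Theorem \ref{th:dec} have vanishing measure, so $P_j$ is the limit in measure of $K$-regular sets $V_k$, with $K=C(\Omega)\theta^{-d-1}$.

In case (b) let $M=SO(d)$ and $u_k=u$. In case (a) let $M=\Skew$ and take $u_k$ from Theorem \ref{th:dens}. By Lemma \ref{lem:prune} we may then pass to a subsequence of $(u_k)_k$, remove from $V_k$ a set of measure at most $1/k$, and multiply $K$ by $C(d)$, so that $u_k$ is admissible on the $K$-regular set $V_k$.

In both cases, Theorem \ref{th:reg} and Lemma \ref{lem:basic}(ii) give $M$-rigid motions $\tilde a_k$ such that $v_k=(u_k-\tilde a_k)\chi_{V_k}$ satisfies
\begin{align*}
\Vert\nabla v_k\Vert_{L^p(\Omega)}&\le C_\theta\Vert\dist(\nabla u_k,M)\Vert_{L^p(V_k)},\\
\Vert v_k\Vert_{L^q(\Omega)}&\le qC_\theta|V_k|^{\frac1q+\frac1d-\frac1p}\Vert\dist(\nabla u_k,M)\Vert_{L^p(V_k)}
\end{align*}
for all $q$ as in the theorem. The right-hand sides converge to those in \eqref{eq:main}, and $\hd(J_{v_k})$ is bounded by \eqref{eq:upper}. By Theorem \ref{th:comp}, along a subsequence, $v_k\to v\in GSBV^p(\Omega;\R^d)$ a.e.\ and $\nabla v_k\rightharpoonup\nabla v$ in $L^p$. As $u_k\to u$ in measure, the affine maps $\tilde a_k$ converge in measure on $P_j$. They therefore converge to an $M$-rigid motion $a_j$, and $v=(u-a_j)\chi_{P_j}$. Now \eqref{eq:main} follows by lower semicontinuity. \eop

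\subsection{Functions with small jump sets}

\begin{corollary}\label{cor:small}
Let $\theta\in(0,1]$, $1<p<\infty$ and $u\in GSBD^p(\Omega)$. There is a set $F\subset\Omega$ of finite perimeter with
\begin{gather*}
\hd\big((\Omega\cap\partial^*F)\setminus J_u\big)\le\theta\,\hd(J_u),\\
\hd(\partial^*F)+|F|^\gamma\le C(\Omega)\,\hd(J_u),
\end{gather*}
such that \eqref{eq:main} holds on $\Omega\setminus F$ with a single infinitesimal rigid motion. The same is true for $u\in GSBV^p(\Omega;\R^d)$ with a rotation and with $\dist(\nabla u,SO(d))$ in place of $e(u)$.
\end{corollary}

\Proof Apply Theorem \ref{th:main} with $J=J_u$, let $P_1$ be a piece of largest volume, and put $F=\Omega\setminus P_1$. For $j\ge2$ we have $|P_j|\le|\Omega|/2$. The trace and relative isoperimetric inequalities in $\Omega$ thus give $\hd(\partial^*P_j)\le C\hd(\Omega\cap\partial^*P_j)$. Summing over $j\ge2$ and using \eqref{eq:cut}, we get $\hd(\partial^*F)\le C\hd(J_u)$. The bound on $|F|$ follows from the isoperimetric inequality. \eop

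For $d=p=2$ and $\theta=1$, this contains \cite[Theorem 1.1]{F1}.

\subsection{Proof of Theorem \ref{th:lower}}

The example is a hinge made of many thin bent strips, each containing three smaller copies of the previous hinge.

\step{Step I (A hierarchy of hinges):} Let $Q=(0,1)^2$, with center $z$, and let $W$ be the skew symmetric matrix of the rotation by $\pi/2$. Fix an integer $N\ge4$ and put $h=1/(2N)$. Let $\phi$ be the continuous function on $[0,1]$ which is $0$ on $[0,\frac18]\cup[\frac78,1]$, equals $\frac14$ on $[\frac38,\frac58]$, and is affine in between. For $0\le i<N$ consider the strip
$$S_i=\{x\in Q:ih<x_2-\phi(x_1)<(i+1)h\}.$$
Its parts above the intervals $(0,h)$, $(\frac12,\frac12+h)$ and $(1-h,1)$ are squares $Q_{i1},Q_{i2},Q_{i3}$ of side $h$. Their centers $z_{ik}$ span a triangle of area at least $\frac7{64}$. So the barycentric coordinates $\alpha_{ik}$ of $z$ satisfy $|\alpha_{ik}|\le5$, and
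\begin{equation}\label{eq:bary}
\sum\nolimits_{k=1}^3\alpha_{ik}W(x-z_{ik})=W(x-z).
\end{equation}

Let $u_0(x)=x_1W(x-z)$ on $Q$. Given $u_m$, define $v_{ik}$ on $S_i$ by
$$v_{ik}(x)=\begin{cases}0&\text{to the left of }Q_{ik},\\ h\,u_m\big(z+h^{-1}(x-z_{ik})\big)&\text{in }Q_{ik},\\ W(x-z_{ik})&\text{to the right of }Q_{ik}.\end{cases}$$
Set $u_{m+1}=\sum_k\alpha_{ik}v_{ik}$ on $S_i$ and $u_{m+1}=0$ outside the strips. Each $u_m$ is piecewise polynomial on a finite polygonal partition. The strain of $u_{m+1}$ vanishes outside the squares $Q_{ik}$. Its jump set lies in the boundaries of the strips and squares and in $3N$ copies of $J_{u_m}$ scaled by $h$. Hence
$$\int_Q|e(u_{m+1})|^p\le3N5^ph^2\int_Q|e(u_m)|^p,\qquad\mathcal H^1(J_{u_{m+1}})\le CN+\tfrac32\mathcal H^1(J_{u_m}).$$
Since $|e(u_0)|\le1$ and $J_{u_0}=\emptyset$, we obtain
\begin{equation}\label{eq:ex}
\int_Q|e(u_m)|^p\le(5^p/N)^m,\qquad\mathcal H^1(J_{u_m})\le CN2^m.
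\end{equation}

A \emph{channel} is a subset of $Q$ of the form $\{x:0<x_1<1,\ x_2-g(x_1)\in T\}$, where $T$ is an open interval and $g$ is $1$-Lipschitz with $g(0)=g(1)=0$. Its width is $|T|$. We claim that there are $N^m$ disjoint channels of width $h^m$ in which $u_m$ has no jumps, has trace $0$ on the left end, and has trace $W(x-z)$ on the right end. For $m=0$ take $Q$ itself. Given such a channel for $u_m$ and an index $i$, follow its three scaled copies in $Q_{i1},Q_{i2},Q_{i3}$ and join them along translates of the graph of $\phi$. The traces match at the sides of the squares, and by \eqref{eq:bary} the trace on the right end is $W(x-z)$. This proves the claim. The total width of the channels is $(Nh)^m=2^{-m}$.

\step{Step II (The lower bound):} Let $m\ge2$ and $N=2^m$. Extend $u_m$ by $0$ to $(-1,0]\times(0,1)$ and by $W(x-z)$ to $[1,2)\times(0,1)$, and prolong the channels horizontally. The statement is invariant under translations and dilations, so we may assume that $\Omega$ contains the closure of $R=(-1,2)\times(0,1)^{d-1}$. Let $u(x)=(u_m(x_1,x_2),0,\dots,0)$ on $R$ and $u=0$ elsewhere. By \eqref{eq:ex},
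$$\int_\Omega|e(u)|^p\le5^{pm}2^{-m^2},\qquad\hd(J_u)\le C4^m.$$
The prolonged channels, multiplied by $(0,1)^{d-2}$, do not meet $J_u$.

Let $\theta\le c_08^{-m}$ and let $(P_j)_j$ satisfy \eqref{eq:cut} with $J=J_u$. Then the boundary of the partition inside the channels has measure at most $Cc_02^{-m}$. Each channel is straightened by a volume preserving shear which is bi-Lipschitz with constant $2$. We slice in the direction $e_1$ and choose $c_0=c_0(d)$ small. Then all functions $\chi_{P_j}$ are a.e.\ constant along a family of slices of $\hd$-measure at least $2^{-m-1}$. Along each such slice, $\nabla u=0$ for $x_1\in(-1,0)$, and $\nabla u=W$ (extended by zeros) for $x_1\in(1,2)$. Therefore, for arbitrary matrices $A_j$,
\begin{equation}\label{eq:low}
\sum\nolimits_j\int_{P_j}|\nabla u-A_j|^p\ge2^{-m-1}\min_A\big(|A|^p+|W-A|^p\big)\ge2^{-m-p}.
\end{equation}
This is at least $2^{m^2-m-p}5^{-pm}$ times $\int_\Omega|e(u)|^p$. Given a small $\theta$, we take the largest $m$ with $\theta\le c_08^{-m}$. Then $m\ge c\log(1/\theta)$, and the first assertion follows.

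For the second assertion let $y(x)=x+\eps u(x)$. Then $J_y=J_u$, and \eqref{eq:low} holds for $y$ with the additional factor $\eps^p$ on the right. Since $\nabla u$ is bounded,
$$\dist(\nabla y,SO(d))\le\eps|e(u)|+O(\eps^2)$$
uniformly in $\Omega$. It suffices to take $\eps$ small. \eop

\end{document}
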